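\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,enumitem,hyperref}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmAp}{Theorem A$'$}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{conjecture}[theo]{Conjecture}
\newtheorem{que}[theo]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\avg}{avg}

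\begin{document}

\title{Actions of automorphism groups of free groups on manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a finite index subgroup of $\Aut(F_n)$ or $\Out(F_n)$ has no faithful $C^1$-action on a compact manifold of dimension less than $(n-3)/5$. For $\Aut(F_n)$ this is the correct order of growth. We also show that a measure preserving $C^1$-action of $\Aut(F_n)$ has finite image once $n$ is large in terms of the dimension alone. The proofs adapt an argument of Gonen Cohen for $p$-adic lattices to products of Kazhdan groups.
\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Brown, Fisher, and Hurtado \cite{BFH1,BFH2} confirmed Zimmer's conjecture that a finite index subgroup of $\SL_n(\Z)$ can act smoothly on a compact manifold of dimension less than $n-1$ only through a finite group. Gonen Cohen \cite{GC} recently obtained an analogue for lattices in $p$-adic groups, where the dynamics takes place over a totally disconnected base. Here we carry the central step of that argument over to the automorphism group $\Aut(F_n)$ of a free group, for which there is no ambient algebraic group at all. We find that, as for $\SL_n(\Z)$, the dimension needed for a faithful action grows linearly with $n$.

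A manifold will always be compact, connected, of positive dimension, and with empty boundary. We write $\Diff^1(M)$ for its group of $C^1$-diffeomorphisms. A \emph{Kazhdan group} is a discrete group with property (T), and $\SAut(F_n)$ is the preimage of $\SL_n(\Z)$ in $\Aut(F_n)$.

\begin{thmA}
Let $\Gamma$ be a finite index subgroup of $\Aut(F_n)$ or $\Out(F_n)$, and let $\alpha:\Gamma\to\Diff^1(M)$ be an action on a manifold of dimension $d$. Assume that one of the following holds:
\begin{itemize}
\item $n\geq 5d+4$;
\item $n\geq 3d+4$ and $\alpha(\Gamma)$ preserves a Borel probability measure on $M$.
\end{itemize}
Then $\ker\alpha$ is infinite. In fact it contains a copy of a finite index subgroup of $\Aut(F_4)$.
\end{thmA}

As we explain in Section~\ref{sect:outline}, Theorem~A is a consequence of a general statement about commuting subgroups of $\Diff^1(M)$. The number of factors plays the part of the rank.

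\begin{thmAp}
Let $\Gamma_1,\ldots,\Gamma_k$ be Kazhdan groups, and let $\alpha:\Gamma_1\times\cdots\times\Gamma_k\to\Diff^1(M)$ be an action on a manifold of dimension $d$. Then the number of indices $i$ for which $\alpha(\Gamma_i)$ is infinite is
\begin{itemize}
\item at most $5d/4$;
\item at most $3d/4$ if the action preserves a Borel probability measure on $M$.
\end{itemize}
\end{thmAp}

For a higher rank lattice an infinite kernel forces a finite image, by Margulis' Normal Subgroup Theorem. This fails for $\Aut(F_n)$, which maps onto $\GL_n(\Z)$. Nevertheless, a further argument gives finiteness in the measure preserving setting of Zimmer's original conjecture.

\begin{thmB}
There is an absolute constant $C$ with the following property. Let $\Gamma$ be $\Aut(F_n)$, $\SAut(F_n)$ or $\Out(F_n)$, and let $\alpha:\Gamma\to\Diff^1(M)$ be an action on a manifold of dimension $d$ that preserves a Borel probability measure. If $n\geq Cd^5$, then $\alpha(\Gamma)$ is finite.
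\end{thmB}

The image need not be trivial, because every finite quotient of $\Gamma$ acts faithfully on some closed surface.

\subsection{\normalfont{\textit{Brief history}}}
The analogy between $\Aut(F_n)$ and $\GL_n(\Z)$ raises the question of whether Zimmer's conjecture has a counterpart for $\Aut(F_n)$. Earlier work on it is of two kinds.

The first kind uses torsion. Bridson and Vogtmann \cite{BV} proved that for $n\geq3$ the group $\SAut(F_n)$ acts trivially on homology spheres of dimension less than $n-1$. Ye \cite{Ye} obtained the same conclusion for orientable manifolds whose Euler characteristic is not divisible by $6$. These theorems apply even to homeomorphisms. However, they depend on the topology of $M$ and not just on its dimension, and they say nothing about torsion-free subgroups of finite index.

The second kind concerns dimension one. Farb and Franks \cite{FF} studied $C^2$-actions of $\Aut(F_n)$ on the circle. Baik, Kim, and Koberda \cite{BKK} showed that for $n\geq 3$ no finite index subgroup acts faithfully on it by $C^2$-diffeomorphisms. To our knowledge, no lower bound tending to infinity with $n$ was known for the dimension of a faithful smooth action on an arbitrary manifold.

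There is also a literature on general Kazhdan groups. Zimmer \cite{Z2} showed that a volume preserving action of a Kazhdan group with a measurable invariant metric has discrete spectrum. Fisher and Silberman \cite{FS} used this to produce groups with no non-trivial volume preserving actions. Furman and Monod \cite{FM} studied volume preserving actions of products of Kazhdan groups under ergodicity assumptions on the factors, and theirs is the closest precursor of Theorem~A$'$. The recent preprint \cite{T26} finds invariant smooth metrics for volume preserving $C^\infty$-actions of several classes of lattices with property (T). The first assertion of Theorem~A$'$ needs neither an invariant volume nor any ergodicity.

\subsection{\normalfont{\textit{Dimension numerology}}}
Let $\delta(n)$ be the least dimension of a manifold on which some finite index subgroup of $\Aut(F_n)$ acts faithfully by $C^1$-diffeomorphisms. The group $\Aut(F_n)$ acts real-analytically on $\operatorname{Hom}(F_n,\SU(2))=\SU(2)^n$, and the action is faithful because $F_n$ embeds in $\SU(2)$. Theorem~A therefore gives
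\[
\frac{n-3}{5}\leq\delta(n)\leq 3n .
\]

We do not expect our thresholds to be sharp, least of all the one in Theorem~B. The smallest infinite actions that we know are on $\R\mathbb{P}^{n-2}$. They come from homomorphisms of finite index subgroups of $\Aut(F_n)$ onto finite index subgroups of $\SL_{n-1}(\Z)$, see \cite{GL}. This suggests the following, which we do not prove.

\begin{conjecture}
If $\dim M<n-2$, then every $C^1$-action of a finite index subgroup of $\Aut(F_n)$ on $M$ has finite image.
\end{conjecture}

Similarly, the action of $\SL_3(\Z)^k$ on $(\R\mathbb{P}^2)^k$ shows that the first bound in Theorem~A$'$ cannot be lowered below $d/2$.

\begin{que}
Does Theorem~A$'$ hold with $d/2$ in place of $5d/4$?
\end{que}

\subsection{\normalfont{\textit{Realising mapping classes}}}
Let $N_n$ be the connected sum of $n$ copies of $S^1\times S^2$. Its mapping class group contains a copy of $\Out(F_n)$ with finite index \cite{BBP}. Taking $d=3$ in Theorem~A, we see that the Nielsen realisation problem for this group has no solution even virtually.

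\begin{corC}
For $n\geq 19$, no finite index subgroup of the mapping class group of $N_n$ lifts to $\Diff^1(N_n)$.
\end{corC}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof outline}\label{sect:outline}

We begin with the reduction to Theorem~A$'$. Fix a basis $x_1,\ldots,x_n$ of $F_n$. For $J\subset\{1,\ldots,n\}$ let $G_J\leq\SAut(F_n)$ be the copy of $\SAut(F_{|J|})$ that acts on $\langle x_j:j\in J\rangle$ and fixes the other basis elements. Disjoint sets give commuting subgroups, and $G_J$ is a Kazhdan group when $|J|\geq4$ (Theorem~\ref{theo:autT}).

\begin{proof}[Proof of Theorem~A assuming Theorem~A$'$]
Suppose first that $\Gamma\leq\Aut(F_n)$. Put $k=\lfloor n/4\rfloor$, choose disjoint sets $J_1,\ldots,J_k$ of size $4$, and let $\Gamma_i=\Gamma\cap G_{J_i}$. These are commuting Kazhdan groups. Since $k\geq(n-3)/4$, we have $k>5d/4$ in the first case and $k>3d/4$ in the second. So some $\alpha(\Gamma_i)$ is finite, and $\ker\alpha$ contains a finite index subgroup of $G_{J_i}$.

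If $\Gamma\leq\Out(F_n)$, we apply this to its preimage in $\Aut(F_n)$. The group $G_{J_i}$ fixes at least two basis elements, so it contains no non-trivial inner automorphism and embeds in $\Out(F_n)$.
\end{proof}

The proof of Theorem~A$'$ has three steps, which correspond to those of \cite{BFH1,GC}. We work throughout with a single invariant measure, and only in the last line do we return to the whole manifold. We usually suppress $\alpha$ from the notation.

\subsection*{Step 1: An invariant measure with zero exponents}
Fix a smooth Riemannian metric on $M$, and set
\[
\ell(\gamma,x)=\max\{\log\|D_x\gamma\|,\ \log\|(D_x\gamma)^{-1}\|\}\geq0 .
\]
Each finitely generated group $\Gamma$ is given a finite symmetric generating set $S$ containing the identity, and $\mu$ is the uniform measure on $S$. For a product we use the product of the generating sets.

\begin{defn}
A $\Gamma$-invariant probability measure $\nu$ on $M$ has \emph{zero exponents} if
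\[
\lim_{t\to\infty}\frac1t\iint\ell(\gamma,x)\,d\nu(x)\,d\mu^{*t}(\gamma)=0 .
\]
\end{defn}

\begin{theo}\label{theo:step1}
Let $\Gamma_1\times\cdots\times\Gamma_k$ be a product of finitely generated groups acting by $C^1$-diffeomorphisms on a manifold of dimension $d$. Then there is a set $I$ of at least $k-d$ indices such that $\Gamma_I=\prod_{i\in I}\Gamma_i$ has an ergodic invariant probability measure with zero exponents. If the whole product preserves a probability measure, we may take $|I|\geq k-d/2$.
\end{theo}

This is where we use the idea of \cite[Section 6]{GC}, which builds on work of Brown, Damjanovi\'c, and Zhang \cite{BDZ}. A $\Z^k$-action on a bundle with fibre $M$ has at most $d$ Lyapunov functionals, so they have a common zero in $\R^k\setminus\{0\}$ when $k>d$. The zero may be irrational, but after suspending one can still apply the Avila--Viana invariance principle in its direction. In \cite{GC} the group $\Z^k$ lies in a $p$-adic split torus. For us it is generated by $k$ independent random walks.

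\subsection*{Step 2: Property (T)}
The following is a form of a result of Zimmer \cite{Z2}.

\begin{prop}\label{prop:metric}
Let a Kazhdan group $\Gamma$ act on $M$ by $C^1$-diffeomorphisms, and let $\nu$ be an ergodic invariant probability measure with zero exponents. Then $\Gamma$ preserves a measurable Riemannian metric, defined $\nu$-almost everywhere.
\end{prop}

We then show that $\nu$ is measurably a homogeneous space of a compact Lie group, of dimension at most $d$. This takes the place of strong property (T) and of the known cases of the Hilbert--Smith conjecture.

\begin{theo}\label{theo:homog}
Let a Kazhdan group $\Gamma$ act on $M$ by $C^1$-diffeomorphisms. Suppose that it preserves an ergodic probability measure $\nu$ and a measurable Riemannian metric defined $\nu$-almost everywhere. Then there are
\begin{enumerate}[label=(\roman*)]
\item a compact Lie group $K$ and a homomorphism $\psi:\Gamma\to K$ with dense image;
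\item a closed subgroup $L\leq K$ containing no non-trivial normal subgroup of $K$;
\item a measurable map $\varphi:K\to M$ that induces an isomorphism of measure preserving $\Gamma$-actions from $K/L$ to $(M,\nu)$.
\end{enumerate}
Moreover, the space $W$ of $\Gamma$-invariant measurable sections of $\varphi^*TM$ satisfies
\[
\dim K/L\leq\dim W\leq d .
\]
\end{theo}

Here $K$ carries its Haar measure, for which $\Gamma$ is ergodic. So the pointwise inner product of two elements of $W$ is almost everywhere constant. This makes $W$ a Euclidean space which embeds isometrically in almost every fibre, and proves that $\dim W\leq d$.

\subsection*{Step 3: Counting compact factors}
We need two facts about compact Lie groups.

\begin{lem}\label{lem:closure}
If a Kazhdan group has dense image in a compact Lie group $H$, then the Lie algebra of $H$ is a sum of simple ideals of rank at least $2$.
\end{lem}

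\begin{proof}
After passing to a finite index subgroup, $H$ is connected. If the conclusion failed, $H$ would map onto the circle or onto $\operatorname{SO}(3)$. A Kazhdan group has finite image in both of these groups; for the second see \cite{Z1}.
\end{proof}

\begin{lem}\label{lem:codim}
Let $\mathfrak s_1,\ldots,\mathfrak s_q$ be compact simple Lie algebras of rank at least $2$. A subalgebra $\mathfrak l$ of $\bigoplus_i\mathfrak s_i$ that contains none of the $\mathfrak s_i$ has codimension at least $4q$.
\end{lem}

\begin{proof}
We have $\dim\mathfrak s_i\geq 8$, and the isometry group of a connected $c$-dimensional manifold has dimension at most $c(c+1)/2$. So proper closed subgroups of the adjoint group of $\mathfrak s_i$ have codimension at least $4$. Taking normalisers, the same holds for proper subalgebras of $\mathfrak s_i$.

Let $A$ be the set of $i$ for which $\mathfrak l$ projects onto $\mathfrak s_i$, and let $\mathfrak l'=\mathfrak l\cap\bigoplus_{i\in A}\mathfrak s_i$. Then
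\[
\operatorname{codim}\mathfrak l\geq 4(q-|A|)+\sum_{i\in A}\dim\mathfrak s_i-\dim\mathfrak l' .
\]
As $\mathfrak l$ is reductive, $\mathfrak l'$ is a direct sum of minimal ideals of $\mathfrak l$. For $i\in A$, each of them projects to $\mathfrak s_i$ either trivially or isomorphically. At most one does so isomorphically, because they commute. Each of them projects non-trivially to at least two factors, since otherwise it would equal some $\mathfrak s_i$. Hence $\dim\mathfrak l'\leq\frac12\sum_{i\in A}\dim\mathfrak s_i$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~A$'$]
Let $I$ be given by Theorem~\ref{theo:step1}. It is enough to show that $\alpha(\Gamma_i)$ is infinite for at most $d/4$ indices $i\in I$. By Proposition~\ref{prop:metric} we may apply Theorem~\ref{theo:homog} to the Kazhdan group $\Gamma_I$.

The groups $K_i=\overline{\psi(\Gamma_i)}$ commute and generate $K$, so they are normal in $K$. Their Lie algebras are semisimple by Lemma~\ref{lem:closure}, and so form a direct sum. Let $I_1$ be the set of $i\in I$ with $K_i$ infinite. For $i\in I_1$ the identity component of $K_i$ is not contained in $L$, so some simple ideal of $\operatorname{Lie}(K_i)$ is not contained in $\operatorname{Lie}(L)$. Applying Lemma~\ref{lem:codim} to the sum of these ideals gives
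\[
4|I_1|\leq\dim K/L\leq\dim W .
\]

For $i\in I\setminus I_1$ the group $\Lambda_i=\Gamma_i\cap\ker\psi$ has finite index in $\Gamma_i$. Let $x=\varphi(g)$ for a typical $g\in K$. Each $\Lambda_i$ fixes $x$, acts orthogonally on $T_xM$, and fixes the values at $g$ of the elements of $W$. We obtain commuting representations $\Lambda_i\to\operatorname{O}(d-\dim W)$. Let $I_2$ be the set of $i$ for which the image is infinite. By Lemma~\ref{lem:closure}, the Lie algebras of the closures of these images are semisimple of rank at least $2$, and again they form a direct sum. Comparing ranks gives
\[
4|I_2|\leq d-\dim W .
\]

Thus $|I_1|+|I_2|\leq d/4$. For every other $i\in I$, a finite index subgroup of $\Gamma_i$ fixes $x$ with trivial derivative. That subgroup acts trivially on $M$ by Thurston's stability theorem (Theorem~\ref{theo:thurston}).
\end{proof}

\subsection*{Paper outline}
Sections~\ref{sect:kazhdan} and~\ref{sect:dynamics} collect background on property (T) and on smooth ergodic theory. Theorem~\ref{theo:step1} is proved in Section~\ref{sect:invariance}. Proposition~\ref{prop:metric} and Theorem~\ref{theo:homog} are proved in Section~\ref{sect:homog}, which finishes the proof of Theorems~A$'$ and~A. Section~\ref{sect:averaging} is devoted to Theorem~B.

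%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Kazhdan groups}\label{sect:kazhdan}

Our reference for property (T) is \cite{BHV}. The class of Kazhdan groups is closed under finite products and under passing to finite index subgroups. A Kazhdan group $\Gamma$ is finitely generated and has finite abelianisation. For each finite generating set $S$ there is $\kappa>0$ such that, in every orthogonal or unitary representation $\mathcal H$,
\begin{equation}\label{eq:T}
\kappa\,\dist(v,\mathcal H^\Gamma)\leq\max_{s\in S}\|sv-v\|\qquad\text{for all }v\in\mathcal H .
\end{equation}

A \emph{Nielsen automorphism} of $F_m$ multiplies one basis element $x_i$ on the left or on the right by $x_j^{\pm1}$, where $j\neq i$, and fixes the others. These automorphisms generate $\SAut(F_m)$.

\begin{theo}\label{theo:autT}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item The group $\SAut(F_m)$ has property (T) for all $m\geq4$.
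\item There is an absolute constant $C_1\geq1$ such that, for $m\geq9$, inequality \eqref{eq:T} holds for $\SAut(F_m)$ and the Nielsen automorphisms with $\kappa=(C_1m)^{-1/2}$.
\end{enumerate}
\end{theo}

Part (a) is due to Kaluba, Nowak, and Ozawa \cite{KNO} for $m=5$, to Kaluba, Kielak, and Nowak \cite{KKN} for $m\geq6$, and to Nitsche \cite{Ni} for $m=4$. Part (b) is the estimate of Kazhdan constants in \cite{KKN}.

\begin{rem}
The case $m=4$ affects only the constants in Theorem~A, since we could use sets $J_i$ of size $5$ instead. Part (b) is needed only for Theorem~B.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Facts from smooth dynamics}\label{sect:dynamics}

\subsection{Commuting random walks}
Let $\Gamma=\Gamma_1\times\cdots\times\Gamma_k$ act on $M$ as in Theorem~\ref{theo:step1}, with generating sets $S_i$ and uniform measures $\mu_i$. In place of the suspension space of a lattice action we use $B\times M$, where
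\[
(B,\beta)=\prod_{i=1}^k(S_i,\mu_i)^{\Z}.
\]
A point of $B$ is written $b=(b_{i,t})$. We call the coordinates with $t<0$ the \emph{past} and the others the \emph{future}. Let $\sigma_i$ replace $b_{i,t}$ by $b_{i,t+1}$ and leave the other sequences alone. The maps
\[
T_i(b,x)=(\sigma_ib,\ b_{i,0}x)
\]
commute, and so define an action $a\mapsto T^a$ of $\Z^k$ that covers an action $a\mapsto\sigma^a$ on $B$. We write $T^a(b,x)=(\sigma^ab,c(a,b)x)$ with $c(a,b)\in\Gamma$.

\begin{prop}\label{prop:stationary}
There is an ergodic $\Z^k$-invariant probability measure $\hat\nu=\int\delta_b\otimes\nu_b\,d\beta(b)$ on $B\times M$ such that $\nu_b$ depends only on the past of $b$. If $\Gamma$ preserves a probability measure, we may take $\nu_b$ to be constant.
\end{prop}

\begin{proof}
Convolutions by the $\mu_i$ commute. By the Markov--Kakutani theorem, the compact convex set of probability measures that are stationary for every $\mu_i$ is non-empty. Let $\nu_0$ be an extreme point or, in the second case, an ergodic $\Gamma$-invariant measure. In both cases every $\Gamma$-invariant set is null or conull for $\nu_0$.

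Let $(B^+,\beta^+)$ be the space of futures. Each $T_i$ preserves $\beta^+\otimes\nu_0$. The product $T_1\cdots T_k$ is the skew product of the $\mu$-random walk, and so it is ergodic by Kakutani's random ergodic theorem. Let $\hat\nu$ be the natural extension of $\beta^+\otimes\nu_0$ to $B\times M$. Its disintegration is
\[
\nu_b=\lim_{t\to\infty}\Big(\prod_ib_{i,-1}\cdots b_{i,-t}\Big)_*\nu_0 .
\]
See \cite[Chapter 2]{BQ} for these facts.
\end{proof}

\subsection{Oseledets' Theorem}
We apply the higher rank multiplicative ergodic theorem \cite[Theorem 2.4]{BRHW} to the derivative cocycle, which is bounded on generators.

\begin{theo}\label{theo:oseledets}
There are distinct linear functionals $\lambda_1,\ldots,\lambda_p$ on $\R^k$, with $p\leq d$, and for $\hat\nu$-almost every $(b,x)$ a splitting $T_xM=\bigoplus_jE_j(b,x)$ into non-zero subspaces, such that
\[
\lim_{|a|\to\infty}\frac{\log\|D_xc(a,b)v\|-\lambda_j(a)}{|a|}=0\qquad\text{for }v\in E_j(b,x)\setminus\{0\}.
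\]
\end{theo}

Put $\chi(a)=\max_j|\lambda_j(a)|$. By bounded convergence, $\log\|D_xc(a,b)\|-\max_j\lambda_j(a)$ is $o(|a|)$ in $L^1(\hat\nu)$. The inverse of the fibre derivative of $T^a$ is that of $T^{-a}$ at the image point. Hence
\begin{equation}\label{eq:chi}
\int\ell(c(a,b),x)\,d\hat\nu(b,x)=\chi(a)+o(|a|)\qquad\text{for }a\in\Z^k .
\end{equation}

\subsection{The Avila--Viana invariance principle}
Let $f$ be an invertible measure preserving transformation of a Lebesgue probability space $X$. Let $F(\xi,x)=(f\xi,F_\xi x)$ be a measurable map of $X\times M$, where the $F_\xi$ range over a finite subset of $\Diff^1(M)$. The following is a special case of \cite[Theorem B]{AV}, which extends a theorem of Ledrappier on linear cocycles.

\begin{theo}\label{theo:AV}
Let $\mathcal B_0$ be a $\sigma$-algebra on $X$ whose iterates under $f$ generate the full $\sigma$-algebra mod $0$. Suppose that $f^{-1}\mathcal B_0\subset\mathcal B_0$ and that $\xi\mapsto F_\xi$ is $\mathcal B_0$-measurable. Consider an $F$-invariant probability measure that projects to the given measure on $X$. If its smallest fibrewise Lyapunov exponent is non-negative almost everywhere, then its disintegration over $X$ is $\mathcal B_0$-measurable mod $0$.
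\end{theo}

\subsection{Thurston stability}

\begin{theo}[\cite{Th}]\label{theo:thurston}
Let $\Lambda$ be a finitely generated group with finite abelianisation, acting by $C^1$-diffeomorphisms on a connected manifold. If $\Lambda$ fixes a point and acts trivially on the tangent space there, then the action is trivial.
\end{theo}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{theo:step1}: The invariance principle}\label{sect:invariance}

Let $\hat\nu$ be as in Proposition~\ref{prop:stationary}, and set
\[
V=\bigcap_j\ker\lambda_j\subset\R^k,\qquad I=\{i: a_i\neq0\text{ for some }a\in V\}.
\]

\begin{lem}\label{lem:indep}
For $i\in I$, the measure $\nu_b$ does not depend on the sequence $(b_{i,t})_{t\in\Z}$, and it is $\Gamma_i$-invariant for almost every $b$.
\end{lem}

\begin{proof}
Choose $a\in V$ with $a_i>0$. Give $X=[0,1)^k\times B$ the product of Lebesgue measure and $\beta$, and define
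\[
f(\theta,b)=\big(\theta+a-\lfloor\theta+a\rfloor,\ \sigma^{\lfloor\theta+a\rfloor}b\big),\qquad F_{(\theta,b)}=c(\lfloor\theta+a\rfloor,b),
\]
where integer parts are taken coordinatewise. The map $f$ is invertible and measure preserving. The map $F$ preserves the product of Lebesgue measure and $\hat\nu$, whose disintegration is $(\theta,b)\mapsto\nu_b$. The $t$-th iterate of $F$ acts on fibres by $c(\lfloor\theta+ta\rfloor,b)$. As $\chi(a)=0$, \eqref{eq:chi} and the subadditive ergodic theorem show that all fibrewise exponents of $F$ vanish almost everywhere.

Let $\mathcal B_0$ be generated by $\theta$ together with the following coordinates of the $j$-th sequence, for each $j$: its future if $a_j>0$, its past if $a_j<0$, and all of it if $a_j=0$. The integer $\lfloor\theta_j+a_j\rfloor$ is respectively non-negative, non-positive, or zero. It follows that $f^{-1}\mathcal B_0\subset\mathcal B_0$ and that $F_{(\theta,b)}$ is $\mathcal B_0$-measurable. The iterates of $\mathcal B_0$ generate, because $|\lfloor\theta_j-ta_j\rfloor|\to\infty$ whenever $a_j\neq0$.

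By Theorem~\ref{theo:AV}, $\nu_b$ does not depend on the past of the $i$-th sequence. It does not depend on the future either, which proves the first claim. Invariance of $\hat\nu$ under $T_i$ now reads $(b_{i,0})_*\nu_b=\nu_{\sigma_ib}=\nu_b$. Since $b_{i,0}$ is independent of $\nu_b$, this gives the second claim.
\end{proof}

So far the exponents are only known to vanish in directions that mix the factors. To separate the factors we reverse time in one of them.

\begin{lem}\label{lem:reflect}
Suppose that $\nu_b$ does not depend on the $i$-th sequence. Then the set $\{\lambda_1,\ldots,\lambda_p\}$ is invariant under changing the sign of the $i$-th coordinate of $\R^k$.
\end{lem}

\begin{proof}
Let $\tau_i$ be the involution of $B\times M$ that replaces $b_{i,t}$ by $b_{i,-1-t}^{-1}$ and changes nothing else. It preserves $\hat\nu$, by the hypothesis and the symmetry of $\mu_i$. It is the identity on the fibre $M$, it commutes with $T_j$ for $j\neq i$, and $\tau_iT_i\tau_i=T_i^{-1}$. The lemma follows because Theorem~\ref{theo:oseledets} determines the functionals uniquely.
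\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:step1}]
By the two lemmas, $V$ is invariant under changing the sign of any coordinate in $I$. So it contains the corresponding basis vectors, and $V=\R^I$. In particular $|I|=\dim V\geq k-d$.

If $\Gamma$ preserves a measure, we take $\nu_b$ constant, and Lemma~\ref{lem:reflect} applies to every $i$. The non-zero functionals then come in pairs $\pm\lambda$, and so $|I|\geq k-d/2$.

The measure $\nu_0=\int\nu_b\,d\beta$ is $\Gamma_I$-invariant by Lemma~\ref{lem:indep}. Let $a\in V$ be the indicator vector of $I$. Under $\hat\nu$ the point $x$ is independent of the future of $b$, so the pair $(c(ta,b),x)$ has law $\mu_I^{*t}\otimes\nu_0$, where $\mu_I=\bigotimes_{i\in I}\mu_i$. By \eqref{eq:chi}, $\nu_0$ has zero exponents for $\Gamma_I$. The limit in the definition exists for every invariant measure by subadditivity, and it is non-negative. Hence it vanishes for almost every ergodic component of $\nu_0$.
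\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Invariant metrics and compact Lie groups}\label{sect:homog}

In this section $\Gamma$ is a Kazhdan group acting on $M$ by $C^1$-diffeomorphisms, and $\nu$ is an ergodic invariant probability measure.

\subsection{Proof of Proposition~\ref{prop:metric}}
Let $\mathcal P\to M$ be the bundle of inner products on the tangent spaces. Its fibres are copies of the non-positively curved symmetric space $\GL_d(\R)/\operatorname{O}(d)$, and $\Gamma$ maps fibres to fibres isometrically. Integrating the volume of the fibres against $\nu$ gives an invariant measure $\tilde\nu$ on $\mathcal P$, and hence a unitary representation $\pi$ on $L^2(\tilde\nu)$.

Let $\mathcal P_R$ be the set of inner products within distance $R$ of the smooth metric. There is $c>0$ such that $\tilde\nu(\mathcal P_R)\leq e^{cR}$ for $R\geq1$, and such that $\gamma$ carries the fibre of $\mathcal P_1$ over $x$ into $\mathcal P_{1+c\ell(\gamma,x)}$. Since $\nu$ has zero exponents, for every $\varepsilon>0$ we have
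\[
\big\langle\pi(\mu)^t\mathbf 1_{\mathcal P_1},\mathbf 1_{\mathcal P_{\varepsilon t}}\big\rangle\longrightarrow\tilde\nu(\mathcal P_1)>0\qquad\text{as }t\to\infty .
\]
Thus $\|\pi(\mu)\|\geq e^{-c\varepsilon/2}$ for every $\varepsilon$, and so $\|\pi(\mu)\|=1$. As $S$ contains the identity, $\pi$ has almost invariant vectors. By property (T) there is a non-zero invariant function $\Phi\in L^2(\tilde\nu)$.

By ergodicity, $\Phi$ is non-zero and square integrable on almost every fibre. On such a fibre, the integral of $|\Phi|^2$ over the unit ball about a point is a continuous function of that point which vanishes at infinity. The set where it is at least half its maximum is non-empty and compact. The circumcentres of these sets form an invariant measurable section of $\mathcal P$. \qed

\subsection{Discrete spectrum}
From now on $\|\cdot\|_x$ is an invariant measurable metric. Embed $M$ smoothly in some $\R^N$, with Euclidean norm $|\cdot|$, and let $u(x,y)$ be the orthogonal projection of $y-x$ to $T_xM$. Uniformly in $x$, and for each $s\in S$, we have
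\begin{equation}\label{eq:C1}
\begin{aligned}
u(x,y)&=y-x+o(|y-x|),\\
u(sx,sy)&=D_xs\,u(x,y)+o(|y-x|).
\end{aligned}
\end{equation}
Fix $r_0>0$ such that $|u(x,y)|\geq\frac12|y-x|$ when $|y-x|<r_0$. Put $\rho_x(y)=\|u(x,y)\|_x$ for such pairs, and $\rho_x(y)=\infty$ otherwise.

When $\nu$ is a smooth volume, the next lemma is due to Zimmer \cite{Z2}. We handle singular measures by averaging over scales.

\begin{lem}\label{lem:discrete}
The space $L^2(\nu)$ is the closed span of its finite dimensional invariant subspaces.
\end{lem}

\begin{proof}
Let $B_x(t)=\{y:\rho_x(y)\leq e^{-t}\}$ and $h_x(t)=-\log\nu(B_x(t))$. The function $h_x$ is non-negative and non-decreasing. The upper pointwise dimension of a measure on $M$ is at most $d$ almost everywhere, so $\limsup_t h_x(t)/t\leq d$ for almost every $x$. Define probability densities on $(M\times M,\nu\otimes\nu)$ by
\[
p_T(x,y)=\frac1T\int_T^{2T}\frac{\mathbf 1_{B_x(t)}(y)}{\nu(B_x(t))}\,dt .
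\]

Fix $s\in S$, a typical $x$, and $\eta>0$. By \eqref{eq:C1}, for large $t$ both $B_x(t)$ and $s^{-1}B_{sx}(t)$ contain $B_x(t+\eta)$ and are contained in $B_x(t-\eta)$. The $L^1(\nu)$-distance between their normalised indicator functions is therefore at most $2(h_x(t+\eta)-h_x(t-\eta))$. Integrating in $t$ gives
\[
\limsup_{T\to\infty}\int|p_T(sx,sy)-p_T(x,y)|\,d\nu(y)\leq\limsup_{T\to\infty}\frac{4\eta\,h_x(2T+\eta)}{T}\leq8d\eta .
\]
As $\eta$ is arbitrary, bounded convergence shows that the unit vectors $\sqrt{p_T}\in L^2(\nu\otimes\nu)$ are almost invariant. By \eqref{eq:T} there are $\Gamma$-invariant probability densities $p_T'$ with $\|p_T-p_T'\|_1\to0$.

By ergodicity, both marginals of $p_T'\,d\nu\,d\nu$ equal $\nu$. These measures converge weakly to the image of $\nu$ on the diagonal. Approximating in $L^2(\nu)$ by continuous functions, we deduce that
\begin{equation}\label{eq:diag}
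\iint f(x)f(y)\,p_T'(x,y)\,d\nu(x)\,d\nu(y)\longrightarrow\int f^2\,d\nu
\end{equation}
for every bounded real measurable function $f$.

The closed span of the finite dimensional invariant subspaces is $L^2(\mathcal K)$ for a $\sigma$-algebra $\mathcal K$. A bounded invariant function on $M\times M$ is the kernel of a compact operator commuting with $\Gamma$, so it is $\mathcal K\otimes\mathcal K$-measurable. By truncation the same holds for $p_T'$. If $f$ is bounded and $\mathbb E(f\mid\mathcal K)=0$, the left side of \eqref{eq:diag} vanishes, and so $f=0$. Hence $\mathcal K$ is the full $\sigma$-algebra.
\end{proof}

By Mackey's theorem on ergodic actions with discrete spectrum \cite{Ma}, $(M,\nu)$ is isomorphic to $K/L$, where $K$ is a compact metrisable group and $\Gamma$ acts through a homomorphism $\psi:\Gamma\to K$ with dense image. Dividing by the kernel of the action of $K$ on $K/L$, we may assume that $L$ contains no non-trivial normal subgroup. Let $\varphi$ and $W$ be as in Theorem~\ref{theo:homog}. It remains to show that $K$ is a Lie group and that $\dim K/L\leq\dim W$. If $L$ is open then $K$ is finite, so we assume that it is not.

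\subsection{An approximate logarithm}
For $h\in K$, define $\Delta_h:K\to\R^N$ by
\[
\Delta_h(g)=\varphi(gh)-\varphi(g).
\]
It vanishes if $h\in L$, and it is non-zero almost everywhere if $h\notin L$. As $h\to e$ it tends to $0$ in measure. Right translations commute with $\Gamma$, and we now use this to show that $\Delta_h$ is close to an invariant section. We regard elements of $W$ as maps $K\to\R^N$, and write $\|\cdot\|$ for the Euclidean norm on $W$.

\begin{lem}\label{lem:log}
There is a map $w$ from a neighbourhood of $e$ in $K$ to $W$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item We have $w(h)\to0$ as $h\to e$, and $w(h)=0$ if and only if $h\in L$.
\item For every $\varepsilon>0$, all $h,h'$ close enough to $e$ satisfy
\[
\|w(hh')-w(h)-w(h')\|\leq\varepsilon\big(\|w(h)\|+\|w(h')\|\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Set $w=0$ on $L$. Until \eqref{eq:approx}, all limits are taken as $h\to e$ with $h\notin L$. Put
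\[
u_h(g)=u(\varphi(g),\varphi(gh)),\qquad R_h(g)=\rho_{\varphi(g)}(\varphi(gh)).
\]
The function $R_h$ is positive almost everywhere and tends to $0$ in measure. So a median $r(h)$ of $R_h$ is positive and tends to $0$. Let $s\in S$. The measurable metric is comparable to $|\cdot|$ outside a set of arbitrarily small measure, so \eqref{eq:C1} gives
\begin{equation}\label{eq:almost}
\frac{\|u_h(\psi(s)g)-D_{\varphi(g)}s\,u_h(g)\|_{s\varphi(g)}}{R_h(g)}\longrightarrow0\qquad\text{in measure.}
\end{equation}

We apply \eqref{eq:T} twice. First, truncate $\log(R_h/r(h))$ to the interval $[-1,1]$. By \eqref{eq:almost} the resulting functions are almost invariant in $L^2(K)$, so they are asymptotically constant. Since $0$ is a median of each of them, the constants tend to $0$. Thus $R_h/r(h)\to1$ in measure.

Second, the sections $u_h/R_h$ of $\varphi^*TM$ have pointwise norm at most $1$, with equality on sets of measure tending to $1$. They are almost invariant in $L^2$ by \eqref{eq:almost}. So their $L^2$-distance to their orthogonal projections $v_h\in W$ tends to $0$, and $\|v_h\|\to1$.

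Define $w(h)=r(h)v_h$. Then (a) holds near $e$. Using the first line of \eqref{eq:C1}, we also have
\begin{equation}\label{eq:approx}
\frac{\Delta_h-w(h)}{\|w(h)\|}\longrightarrow0\qquad\text{in measure.}
\end{equation}

For (b), let $h,h'\to e$ and put $\Sigma=\|w(h)\|+\|w(h')\|+\|w(hh')\|$, which we may assume is positive. We have the identity
\[
\Delta_{hh'}(g)=\Delta_h(g)+\Delta_{h'}(gh).
\]
Since $W$ is finite dimensional and translation is continuous in measure, $v(gh)-v(g)\to0$ in measure, uniformly over unit vectors $v\in W$. Combining these two facts with \eqref{eq:approx}, we see that $(w(hh')-w(h)-w(h'))/\Sigma$ tends to $0$ in measure. It lies in the finite dimensional space $W$, so it tends to $0$ in norm. In particular $\Sigma\leq3(\|w(h)\|+\|w(h')\|)$ eventually, and (b) follows.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:homog}}
Let $U$ be an open neighbourhood of $e$ on which $w$ is bounded and Lemma~\ref{lem:log}(b) holds with $\varepsilon=1/10$.

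We exclude small subgroups by the doubling argument familiar from Hilbert's fifth problem. By the Peter--Weyl theorem, $U$ contains a closed normal subgroup $K'$ such that $K/K'$ is a Lie group. For $h\in K'$ we have $\|w(h^2)\|\geq\frac95\|w(h)\|$. Since $w$ is bounded on $K'$, it vanishes there. Thus $K'\leq L$, so $K'$ is trivial and $K$ is a Lie group.

Let $\mathfrak m$ be a linear complement to $\operatorname{Lie}(L)$ in $\operatorname{Lie}(K)$. Choose a sphere $\mathbb S\subset\mathfrak m$ about $0$ so small that $\exp\mathbb S\subset U\setminus L$. The map $\omega=w\circ\exp:\mathbb S\to W\setminus\{0\}$ need not be odd or continuous, but it is nearly both.
\begin{enumerate}[label=(\roman*)]
\item Since $w(e)=0$, we have $\|\omega(z)+\omega(-z)\|\leq\frac1{10}(\|\omega(z)\|+\|\omega(-z)\|)$. So the angle between $\omega(z)$ and $-\omega(-z)$ is less than $\pi/15$.
\item As $z'\to z$ we have $\exp z'=(\exp z)h$ with $h\to e$, and so $\|\omega(z')-\omega(z)\|\leq\frac15\|\omega(z)\|$ for $z'$ near $z$. The angle between these two vectors is then less than $\pi/15$.
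\end{enumerate}
By (ii) and compactness, there is $\eta>0$ such that the values of $\omega$ at any two $\eta$-close points make an angle less than $2\pi/15$. Take a finite continuous partition of unity $(\zeta_j)$ on $\mathbb S$ whose supports have diameter less than $\eta$, and a point $z_j$ in each support. The continuous map $\tilde\omega=\sum_j\zeta_j\,\omega(z_j)$ is nowhere zero, and makes an angle less than $2\pi/15$ with $\omega$ at every point.

By (i), the angle between $\tilde\omega(z)$ and $-\tilde\omega(-z)$ is less than $\pi/3$. Hence $z\mapsto\tilde\omega(z)-\tilde\omega(-z)$ is an odd continuous map $\mathbb S\to W\setminus\{0\}$. The Borsuk--Ulam theorem gives $\dim K/L=\dim\mathfrak m\leq\dim W$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~B: The averaging argument}\label{sect:averaging}

Theorem~A$'$ will show that $\SAut(F_m)$ has finite image for some large $m$. We then pass from $m$ to $m+1$ by means of a fixed point theorem. On finite dimensional CAT(0) spaces one could use Helly's theorem for this, as in \cite{Fa,Va}. Our spaces have unbounded or infinite dimension, so we use Theorem~\ref{theo:autT}(b) instead.

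\subsection{Averaging fixed points}
In a complete CAT(0) space $Y$, a finite family $(y_i)$ has a \emph{barycentre}, the point $y$ minimising $\sum_i\dist(y,y_i)^2$. The distance between the barycentres of two families $(y_i)$ and $(y_i')$ is at most $\avg_i\dist(y_i,y_i')$, see \cite{St}. The following condition is of the kind used in \cite{IKN,NS} to transfer spectral gaps to non-linear targets.

\begin{defn}
Let $Q\geq1$. A complete CAT(0) space $Y$ \emph{satisfies $(P_Q)$} if for every finite family $(y_i)$ in $Y$ there is a $1$-Lipschitz map $\Phi$ from $Y$ to a Hilbert space with
\[
\avg_{i,j}\dist(y_i,y_j)^2\leq Q\avg_{i,j}\|\Phi(y_i)-\Phi(y_j)\|^2 .
\]
\end{defn}

This condition passes to finite products with the same constant.

\begin{prop}\label{prop:fixed}
Let $Y$ satisfy $(P_Q)$ and let $m\geq512\,C_1Q$. Suppose that $\SAut(F_{m+1})$ acts on $Y$ by isometries, and that $\SAut(F_m)$ acts through a finite group. Then $\SAut(F_{m+1})$ fixes a point.
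\end{prop}

\begin{proof}
For $1\leq j\leq m+1$, let $H_j$ be the image of $G_{\{1,\ldots,m+1\}\setminus\{j\}}$ in the isometry group of $Y$. These groups are conjugate, so they are all finite. Choose a point $y_j$ fixed by $H_j$ for each $j$. Let $\delta$ be the diameter of this family and $y$ its barycentre.

A Nielsen automorphism $s$ fixes all but two of the $y_j$, and therefore moves those two by at most $2\delta$. Hence
\[
\dist(y,sy)\leq\frac{4\delta}{m+1}.
\]

Fix $j$, and choose $\Phi$ for the family $(gy)_{g\in H_j}$. The function $f(g)=\Phi(gy)$ on $H_j$ satisfies $\|f(gs)-f(g)\|\leq4\delta/(m+1)$ for each Nielsen generator $s$ of $H_j$. Apply Theorem~\ref{theo:autT}(b) to the right regular representation on Hilbert space valued functions. This gives
\[
\avg_{g,g'}\dist(gy,g'y)^2\leq2Q\avg_g\|f(g)-\avg f\|^2\leq2QC_1m\Big(\frac{4\delta}{m+1}\Big)^2\leq\frac{\delta^2}{16}.
\]
The barycentre $y_j'$ of $(gy)_{g\in H_j}$ is thus an $H_j$-fixed point within $\delta/4$ of $y$.

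The new family $(y_j')$ has diameter at most $\delta/2$, and $\dist(y_j,y_j')\leq2\delta$. On iterating, the families converge to a single point. It is fixed by every $H_j$, and hence by every Nielsen automorphism.
\end{proof}

\subsection{Spaces satisfying \texorpdfstring{$(P_Q)$}{(PQ)}}
For a probability measure $\nu$ on $M$, let $L^2(\nu,\mathcal P)$ be the space of measurable sections of $\mathcal P$ whose distance to the smooth metric is square integrable. With the $L^2$-distance it is a complete CAT(0) space. The next lemma is essentially known, see \cite{IKN}. We include a proof because it matters that the constants do not depend on the field.

\begin{lem}\label{lem:PQ}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Symmetric spaces of non-compact type, and the spaces $L^2(\nu,\mathcal P)$, satisfy $(P_2)$.
\item The Bruhat--Tits building of $\PGL_D$ over any non-Archimedean local field satisfies $(P_{4D^2})$.
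\end{enumerate}
\end{lem}

\begin{proof}
Let $y$ be the barycentre of $(y_i)$. The logarithm map $\log_y$ to the tangent cone at $y$ is $1$-Lipschitz. Put $v_i=\log_yy_i$. By the first variation formula, $\sum_i\langle v_i,v\rangle\leq0$ for every $v$ in the cone. Therefore
\[
\avg_{i,j}\dist(v_i,v_j)^2\geq2\avg_i\dist(y,y_i)^2\geq\tfrac12\avg_{i,j}\dist(y_i,y_j)^2 .
\]
For a symmetric space the cone is Euclidean. For $L^2(\nu,\mathcal P)$ we do the same in each fibre and integrate. This proves (a).

For the building, the tangent cone is the cone over a spherical building of type $A_{D-1}$, possibly not thick \cite[Section 4.4]{KL}. Each $v$ in it is uniquely a non-negative combination $\sum_et_ee$ of the unit vectors $e$ along the edges of a chamber. Let $\iota(v)=(t_e)$, viewed in $\ell^2$ of the set of vertices of the spherical building.

On the standard chamber $\{z_1\geq\cdots\geq z_D,\ \sum z_r=0\}$, the coordinates of $\iota$ are $(z_r-z_{r+1})\sqrt{r(D-r)/D}$. So $\iota$ is $\sqrt D$-Lipschitz on chambers. Any two points $v,v'$ lie in a common apartment, which is a Euclidean space tiled by chambers. It follows that $\iota$ is $\sqrt D$-Lipschitz. In that apartment $v-v'=\sum_e(t_e-t_e')e$ has fewer than $2D$ non-zero terms, so
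\[
\dist(v,v')\leq\sqrt{2D}\,\|\iota(v)-\iota(v')\| .
\]
Taking $\Phi=D^{-1/2}\iota\circ\log_y$ proves (b).
\end{proof}

We deduce a finiteness statement for orthogonal representations. It replaces superrigidity with compact image, and it uses Tits' lemma in the same way as \cite[Section 2]{GC}.

\begin{lem}\label{lem:linear}
Let $m\geq2048\,C_1D^2$. Let $N$ be a normal subgroup of $G=\SAut(F_{m+1})$ that meets $\SAut(F_m)$ in a subgroup of finite index, and let $N\leq\Lambda\leq G$ with $[G:\Lambda]<\infty$. Then every homomorphism $\varrho:\Lambda/N\to\operatorname{O}(D)$ has finite image.
\end{lem}

\begin{proof}
Suppose not. The image is a finitely generated linear group, so by Schur's theorem it has an element of infinite order. This element is diagonalisable, so it has an eigenvalue $z$ that is not a root of unity. By \cite[Lemma 4.1]{Ti}, the field generated by $z$ and the matrix entries of $\varrho(\Lambda)$ embeds in a local field $E$ in which $|z|\neq1$. All determinants are $\pm1$, so the image of $\Lambda$ in $\PGL_D(E)$ is unbounded. Hence $\Lambda$ has no fixed point in the associated symmetric space or building $Y_0$.

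Consider the induced action of $G$ on
\[
Y=\{f:G\to Y_0\mid f(g\lambda)=\lambda^{-1}f(g)\text{ for all }\lambda\in\Lambda\}\cong Y_0^{[G:\Lambda]}.
\]
The group $N$ acts trivially, and $Y$ satisfies $(P_{4D^2})$ by Lemma~\ref{lem:PQ}. So Proposition~\ref{prop:fixed} gives a $G$-fixed point. This is a constant function whose value is fixed by $\Lambda$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~B}
By pulling back and restricting, we may assume that $\Gamma=\SAut(F_n)$. Let $m_0=\lceil2048\,C_1d^4\rceil$ and $C=2049\,C_1$, so that $n\geq dm_0$. There are $d$ disjoint subsets $J\subset\{1,\ldots,n\}$ of size $m_0$. Since $d>3d/4$, Theorem~A$'$ shows that one of the groups $G_J$ has finite image. It is conjugate in $\Gamma$ to $\SAut(F_{m_0})$, so $\alpha(\SAut(F_{m_0}))$ is finite.

Suppose that $m_0\leq m<n$ and that $\alpha(\SAut(F_m))$ is finite. We show that $G=\SAut(F_{m+1})$ also has finite image, which proves the theorem by induction. Put $N=G\cap\ker\alpha$, and let $\nu$ be an ergodic $G$-invariant probability measure.

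The group $G$ acts isometrically on $L^2(\nu,\mathcal P)$. By Proposition~\ref{prop:fixed} and Lemma~\ref{lem:PQ}(a) it fixes a point, that is, it preserves a measurable Riemannian metric. Let $K$, $L$, and $\psi$ be given by Theorem~\ref{theo:homog}. Since $K$ acts faithfully on $K/L$, we have $N\leq\ker\psi$.

Assume that $K$ is infinite. Its identity component $K^0$ is semisimple by Lemma~\ref{lem:closure}, and it is not contained in $L$. So some simple ideal $\mathfrak s$ of $\operatorname{Lie}(K)$ acts faithfully by Killing fields on a component of $K/L$. As $\dim K/L\leq d$, this gives $\dim\mathfrak s\leq d(d+1)/2\leq d^2$. The adjoint action of $\psi^{-1}(K^0)$ on $\mathfrak s$ is orthogonal and has infinite image, contrary to Lemma~\ref{lem:linear}.

Thus $K$ is finite, and $\nu$ is carried by the finite orbit of a point $x$. The stabiliser of $x$ contains $N$ and acts orthogonally on $T_xM$, with finite image by Lemma~\ref{lem:linear}. So a finite index subgroup of $G$ fixes $x$ with trivial derivative. By Theorem~\ref{theo:thurston} it acts trivially on $M$, and $\alpha(G)$ is finite. \qed

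%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
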